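\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bS}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N_\Phi}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
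\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Non-uniqueness for compressible Navier--Stokes]{Sharp non-uniqueness for the compressible Navier--Stokes equations in two and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the barotropic compressible Navier--Stokes equations on $\T^d$, with classical constant viscosities and any continuous pressure law. In every dimension $d\ge2$, each smooth initial datum without vacuum is shown to generate infinitely many weak solutions. The main new case is $d=2$, which neither the hypo-viscous theory nor the recent construction for $d\ge3$ reaches. The density is continuous and stays uniformly close to the initial density, and the velocity gradient is integrable. For smooth pressure laws the solutions are smooth outside a closed set of times of Hausdorff dimension zero. The velocity can be placed in any Orlicz class $L^\Phi_tL^\infty_x$ not contained in $L^2_tL^\infty_x$, which is optimal. The proof uses a compressible building block: a shear is driven inside a thin expanding layer, and the mass is then pumped back at negligible cost. We also obtain every continuous compressible Euler flow without vacuum as a strong vanishing viscosity limit.
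\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Background}

A viscous barotropic fluid on the torus $\T^d=(\R/2\pi\Z)^d$, $d\ge2$, is governed by the compressible Navier--Stokes equations (CNS)
\begin{equation}\label{CNS}
\left\{\begin{aligned}
&\p_t\rho+\dv(\rho u)=0,\\
&\p_t(\rho u)+\dv(\rho u\otimes u)+\nabla P(\rho)=\dv\bS(\nabla u),
\end{aligned}\right.
\end{equation}
for the density $\rho>0$ and the velocity $u$. The viscous stress is
\[
\bS(\nabla u)=\mu(\nabla u+\nabla u^{\mathsf T})+\nu(\dv u)\Id,\qquad \mu>0,\quad \nu+\tfrac2d\mu\ge0,
\]
with constant $\mu,\nu$. We write $m=\rho u$, $\cL u=\dv\bS(\nabla u)=\mu\Delta u+(\mu+\nu)\nabla\dv u$, and $\kappa=2\mu+\nu>0$. Unless more is stated, the pressure law $P:(0,\infty)\to\R$ is only assumed continuous. For $\mu=\nu=0$, \eqref{CNS} is the compressible Euler system.

For smooth pressure laws, smooth solutions exist locally in time \cite{Nash}, and globally near a stable equilibrium \cite{MN}. Global finite energy weak solutions were constructed by Lions \cite{Lions} and Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP}. They enjoy weak--strong uniqueness \cite{Germain,FJN}. See \cite{PV} for a recent uniqueness theorem in the plane.

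Since the work of De Lellis--Sz\'ekelyhidi \cite{DS09,DS10}, convex integration has produced many non-unique inviscid compressible flows; see for instance \cite{CDK,GK,MQ}. For the incompressible Navier--Stokes equations, non-uniqueness was proved by Buckmaster--Vicol \cite{BV}. Cheskidov--Luo \cite{CL} obtained it in $L^p_tL^\infty_x$ for all $p<2$ and $d\ge2$, just below the Lady\v zenskaja--Prodi--Serrin space $L^2_tL^\infty_x$. Non-unique solutions that are smooth for positive times were found in \cite{CP,CDP}.

Viscous compressible fluids are more rigid, because the pressure is a function of the density and cannot absorb gradient errors. The first result is due to Y.~Li, Qu, Zeng and D.~Zhang \cite{LQZZ}. They replaced the shear viscosity $-\mu\Delta$ by $\mu(-\Delta)^\alpha$ with $\alpha<1$, and proved non-uniqueness in $L^p_tC^s_x$ for $\alpha+s<2\alpha/p$ and all $d\ge2$. Two recent papers treat the classical viscosity. Huang--Zhou \cite{HZ} proved non-uniqueness from the rest state for $d\ge3$. Their shears are concentrated in a direction orthogonal to both the velocity and the wave vector, so three dimensions are needed. For $d=1$, H.~Li, Qu and M.~Zhang \cite{LQZ} proved uniqueness for continuous positive densities and $m\in C_tL^2_x$. They also constructed non-unique singular solutions, with momentum below $L^2$ and with the convective term defined by a frequency expansion.

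For weak solutions in the usual sense, where $\rho u\otimes u$ is an integrable function, these works leave the two-dimensional problem open. We solve it here.

\subsection{Main results}

\begin{definition}[Weak solutions]\label{Def}
Let $0<T<\infty$. A pair $(\rho,u)$ with $\rho>0$, $\rho,\rho^{-1}\in L^\infty((0,T)\times\T^d)$ and $u\in L^2((0,T)\times\T^d)$ is a weak solution to \eqref{CNS} with initial data $(\rho_0,u_0)$ if
\begin{align*}
\int_0^T\!\!\int\rho\,\p_t\phi+\rho u\cdot\nabla\phi\,dx\,dt&=-\int\rho_0\phi(0)\,dx,\\
\int_0^T\!\!\int\rho u\cdot\p_t\varphi+\rho u\otimes u:\nabla\varphi+P(\rho)\dv\varphi+u\cdot\cL\varphi\,dx\,dt&=-\int\rho_0u_0\cdot\varphi(0)\,dx
\end{align*}
for all scalar $\phi$ and vector-valued $\varphi$ in $C_c^\infty([0,T)\times\T^d)$.
\end{definition}

Our velocities will belong to all of the spaces
\begin{equation}\label{spaces}
L^p_tC^s_x\quad\Big(0\le s<1,\ \ 1\le p<\frac2{1+s}\Big),\qquad L^1_tW^{1,q}_x\quad(1\le q<2).
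\end{equation}
To describe the endpoint $p=2$, call a continuous nondecreasing function $\Phi:[0,\infty)\to[0,\infty)$ a \emph{gauge}, and set
\[
\cN(u)=\int_0^T\Phi(\|u(t)\|_{L^\infty_x})\,dt .
\]
The gauge is \emph{subquadratic} if $\liminf_{y\to\infty}\Phi(y)/y^2=0$. An example is $\Phi(y)=y^2/\log\log(e^e+y)$.

\begin{theorem}[Non-uniqueness for CNS]\label{Thm-main}
Let $d\ge2$, $T>0$, $\ve_*>0$, and let $\Phi$ be a subquadratic gauge. For all smooth data $(\rho_0,u_0)$ with $\rho_0>0$, there are infinitely many weak solutions to \eqref{CNS} such that
\[
\rho\in C([0,T]\times\T^d),\qquad |\rho(t,x)-\rho_0(x)|\le\ve_*,\qquad \cN(u)<\infty,
\]
and $u$ belongs to all the spaces \eqref{spaces}. If $P$ is smooth, each of these solutions is smooth outside a closed set of times of Hausdorff dimension zero.
\end{theorem}

This follows from an approximation theorem.

\begin{theorem}\label{Thm-h}
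Let $d\ge2$. Let $(\wt\rho,\wt u)$ be smooth on $[0,T]\times\T^d$, with
\begin{equation}\label{admissible}
\wt\rho>0,\qquad\p_t\wt\rho+\dv(\wt\rho\wt u)=0,\qquad\frac d{dt}\int\wt\rho\wt u\,dx=0 .
\end{equation}
Fix $\ve_*>0$, a subquadratic gauge $\Phi$, and exponents $p,s,q$ as in \eqref{spaces}. Then there is a weak solution $(\rho,u)$ with initial data $(\wt\rho,\wt u)|_{t=0}$ and the following properties.
\begin{enumerate}[(i)]
\item Regularity: $\rho$ is continuous, $u$ belongs to all the spaces \eqref{spaces}, and $\cN(u)\le\cN(\wt u)+\ve_*$.
\item Renormalization: $\p_tB(\rho)+\dv(B(\rho)u)+(\rho B'(\rho)-B(\rho))\dv u=0$ for every $B\in C^1$.
\item Approximation: $\|\rho-\wt\rho\|_{C_{t,x}}+\|u-\wt u\|_{L^p_tC^s_x}+\|u-\wt u\|_{L^1_tW^{1,q}_x}\le\ve_*$.
\item Singular times: if $P$ is smooth, then $(\rho,u)$ is smooth on $([0,T]\setminus\Sigma)\times\T^d$, where $\Sigma\subset(0,T)$ is compact and has Hausdorff dimension zero.
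\end{enumerate}
\end{theorem}

The restriction on $\Phi$ cannot be removed. This is a consequence of the following fact, whose proof adapts a classical duality argument.

\begin{proposition}\label{Prop-unique}
Let $P\in C^1$, and let $(\rho_c,u_c)$ be a $C^2$ solution to \eqref{CNS} on $[0,T]$ with $\rho_c>0$. Every weak solution with the same initial data and $u\in L^2_tL^\infty_x$ coincides with $(\rho_c,u_c)$.
\end{proposition}

Our last result concerns the inviscid limit.

\begin{theorem}[Vanishing viscosity limit]\label{Thm-limit}
Let $d\ge2$, and let $(\rho,u)\in C([0,T]\times\T^d)$, $\rho>0$, be a weak solution to the compressible Euler equations. For every positive sequence $\ve_n\to0$ there are weak solutions $(\rho_n,u_n)$ to \eqref{CNS}, with viscosities $(\ve_n\mu,\ve_n\nu)$, such that $\rho_n\to\rho$ uniformly and $u_n\to u$ in $L^2_{t,x}\cap L^p_tL^\infty_x$ for all $p<2$.
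\end{theorem}

\noindent\textbf{Comments on main results.}

\smallskip
$(i)$ \textbf{Non-uniqueness in the plane.} We know of no earlier non-uniqueness result for \eqref{CNS} with $d=2$ in the class of Definition \ref{Def}. No condition is placed on the size of the data or on the ratio of the viscosities. The range of $(p,s)$ in \eqref{spaces} is that of \cite{LQZZ} at $\alpha=1$.

\smallskip
$(ii)$ \textbf{Sharpness.} Let $P\in C^1$, and suppose that smooth data have a classical solution on $[0,T]$, as the rest state does. By Theorem \ref{Thm-main} and Proposition \ref{Prop-unique}, the class $\{\cN(u)<\infty\}$ contains exactly one weak solution if $\liminf_{y\to\infty}\Phi(y)/y^2>0$, and infinitely many otherwise. So the condition $u\in L^2_tL^\infty_x$ admits no logarithmic improvement in this setting.

\smallskip
$(iii)$ \textbf{Higher dimensions.} The main theorem of \cite{HZ} concerns the rest state and one fixed pair $(p,s)$. For $d\ge3$, Theorem \ref{Thm-main} adds general smooth data, the sharp Orlicz scale, an integrable viscous stress and a zero-dimensional set of singular times. On the other hand, the densities in \cite{LQZZ,HZ} belong to $C_tC^1_x$, while ours are only continuous.

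\smallskip
$(iv)$ \textbf{Energy.} As in \cite{BV,CL,LQZZ,HZ}, no energy inequality is imposed. We make no claim about uniqueness in the Lions--Feireisl class.

\subsection{Distinctions between two and higher dimensions}

This subsection explains the construction and is not used in the proofs.

\smallskip
$(i)$ \textbf{The Reynolds stress.} Oscillations produce only positive semidefinite stresses, and there is no free pressure to correct the trace. As in \cite{HZ}, we therefore keep the Reynolds stress positive semidefinite and try to reduce its integrated trace.

In the plane this meets an obstruction. Suppose that a stress impulse $S\ge0$ on $\T^2$ creates the shear $(\psi'(x_2),0)$ in a fluid of unit density, where $\av\psi=0$. The $x_1$-average of $S_{22}$ must then be constant, and that of $S_{12}$ equals $-\psi$ up to a constant. Hence
\[
\av{\psi^2}\le\av{S_{11}}\av{S_{22}} .
\]
This is an elementary relative of Serre's determinant inequality \cite{Serre}. As the shear decays, it supplies the stress $\int\av{|u|^2}\,dt=\av{\psi^2}/(2\mu)$. The supply is quadratic in the stress spent, so a small stress cannot be removed in this way. Concentration in $x_2$ does not help.

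\smallskip
$(ii)$ \textbf{The density.} We let the fluid expand. A normal stress $S_{22}$ of fixed size $\beta$ can then be confined to a thin layer, where viscosity and inertia balance it. Its average is negligible. Inside the layer, a shear of amplitude $A$ supplies a stress of order $A^2$ and costs $S_{11}\sim A^2/\beta$. The cost exceeds the supply, but the two point in the same direction, so both count toward the stress to be replaced. Each step thus converts a fraction $\theta\sim\beta$ of the stress into kinetic energy, however small that stress is.

\smallskip
$(iii)$ \textbf{The building blocks.} Each step changes the density in the layer by a factor $1+O(\beta)$, and at least of order $1/\beta$ steps act on nested layers. Left alone, these changes would accumulate. We prevent this by \emph{pumping flows}, which carry mass across the layer with zero mean normal velocity. They use a correlation between density and velocity, as in Modena--Sz\'ekelyhidi \cite{MS}. They need a large tangential stress, but only in a thin strip. One pumping flow resets the density before the shear acts, and another restores it afterwards.

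The blocks are inserted as short pulses at the parabolic scale, the scale also used in \cite{CP,CDP}. The temporal corrector and its density corrector follow \cite{CL,LQZZ}. The idea of concentrating the stress in time comes from \cite{BCV,CL}.

\medskip
\noindent\textbf{Organization.} Section \ref{Sec-iter} states the main iteration and proves a concentration lemma. Section \ref{Sec-pert} constructs the building blocks and the perturbations. Section \ref{Sec-stress} treats the new Reynolds stress. The main results are proved in Section \ref{Sec-proofs}.

\medskip
\noindent\textbf{Notations.} Tori carry normalized measure, and $\av\cdot$ is the average in the fast spatial variable. We use $(\nabla v)_{ik}=\p_kv_i$, $(\dv S)_i=\sum_k\p_kS_{ik}$, and the operator norm on matrices. The temporal support of $R$ is $\supp_tR$. The operator $\Delta^{-1}$ annihilates constants, and
\[
\cR v=\Delta^{-1}\big(\nabla v+\nabla v^{\mathsf T}-(\dv v)\Id\big).
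\]
The matrix $\cR v$ is symmetric, and $\dv\cR v=v$ if $v$ has mean zero. Since its kernel is integrable, $\cR$ is bounded on $C(\T^d)$.

Enumerate the rational pairs $(p_i,s_i)$ allowed in \eqref{spaces}, with $(p_1,s_1)=(1,0)$, and put
\[
\|u\|_{(n)}=\sum_{i\le n}\|u\|_{L^{p_i}_tC^{s_i}_x}+\|u\|_{L^1_tW^{1,2-1/n}_x}.
\]
These norms increase with $n$, and every norm in \eqref{spaces} is bounded by a multiple of one of them.

\section{Main iteration and concentration procedure}\label{Sec-iter}

\noindent\textbf{Main iteration.} Consider the system
\begin{equation}\label{NSR}
\left\{\begin{aligned}
&\p_t\rho+\dv m=0,\\
&\p_tm+\dv(\cF(\rho,m)+R)=0,
\end{aligned}\right.
\qquad\cF(\rho,m)=\frac{m\otimes m}\rho+P(\rho)\Id-\bS\Big(\nabla\frac m\rho\Big).
\end{equation}
A \emph{relaxed solution} is a distributional solution $(\rho,m,R)$ on $[0,T]\times\T^d$ in which $\rho>0$ and $m$ are smooth, and $R$ is continuous, symmetric and positive semidefinite. We write $u=m/\rho$ and measure the stress by
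\[
\cT(R)=\int_0^T\!\!\int\tr R\,dx\,dt .
\]
A subquadratic gauge $\Phi$ is fixed from now on.

\begin{theorem}[Main iteration]\label{Thm-iter}
For every $\delta\in(0,\frac12)$ there is $\theta=\theta(\delta,\mu,\nu)\in(0,1)$ with the following property. Let $(\rho,m,R)$ be a relaxed solution. Let $\rho_*>0$ be a smooth function with $|\rho/\rho_*-1|<\delta$ on $[0,T]\times\T^d$, and let $I\supset\supp_tR$ be relatively open in $[0,T]$. Then for all $\eta>0$ and $n\in\N$ there is a relaxed solution $(\rho',m',R')$ such that
\begin{align}
&\supp_t(\rho'-\rho,m'-m)\subset I\cap(0,T),\qquad\supp_tR'\subset I,\label{it-supp}\\
&|\rho'/\rho_*-1|<\delta,\label{it-rho}\\
&\|u'-u\|_{(n)}\le\eta,\qquad\cN(u')\le\cN(u)+\eta,\label{it-u}\\
&\cT(R')\le(1-\theta)\cT(R)+\eta,\label{it-R}\\
&\int_0^T\!\!\int\rho'|u'-u|^2\,dx\,dt+\cT(R')\le\cT(R)+\eta .\label{it-L2}
\end{align}
If $P$ and $R$ are smooth, so is $R'$.
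\end{theorem}

The bound \eqref{it-rho} has the same $\delta$ as the hypothesis. The theorem can therefore be applied any number of times with the same $\rho_*$ and $\theta$.

\medskip
\noindent\textbf{Concentration procedure.} The next lemma is needed only for the statements about singular times. It uses the classical local theory (see \cite{Nash} and \cite[Chapter 10]{BCD}): for smooth $P$, smooth data with positive density and a smooth force generate a local smooth solution, which continues as long as $\|\rho^{-1}\|_{L^\infty}$ and its Sobolev norms stay bounded.

\begin{lemma}\label{Lem-conc}
Let $P$ be smooth. Let $(\rho,m,R)$ be a smooth relaxed solution, and let $I\supset\supp_tR$ be relatively open in $[0,T]$. For all $\eta>0$ and $N\in\N$ there is a smooth relaxed solution $(\rho',m',R')$ with the same initial data such that
\[
\cT(R')=\cT(R),\qquad\|(\rho'-\rho,u'-u)\|_{C_tC^N_x}\le\eta,\qquad\supp_tR'\subset I'.
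\]
Here $I'$ is a finite union of open intervals $I'_i$ with $\overline{I'}\subset I\cap(0,T)$ and $\sum_i|I'_i|^{1/N}\le1/N$.
\end{lemma}

\begin{proof}
Divide $[0,T]$ into closed intervals of equal length $h$. For small $h$, those intervals $I_i$ that meet $\supp_tR$ lie in $I$. Choose open intervals $I_i'$, with closure in the interior of $I_i$, so short that $\sum_i|I_i'|^{1/N}\le1/N$. Take $0\le\phi_i\in C_c^\infty(I_i')$ with integral one, and set
\[
R'=\sum_i\phi_i(t)\int_{I_i}R\,dt,\qquad Y=-\dv\int_0^t(R'-R)\,dt .
\]
Then $R'\ge0$ and $\cT(R')=\cT(R)$. For each $k$ we have $\|R'\|_{L^1_tC^k_x}\le C_k$ and $\|Y\|_{C_tC^k_x}\le C_kh$. All constants in this proof are independent of $h$ and of the $\phi_i$.

Let $(\rho',u')$ be the smooth solution with force $-\dv R'$ and the given data. Let $T_h\le T$ be the supremum of the times up to which it exists and satisfies $\|(\rho'-\rho,u'-u)\|_{C^2_x}\le\frac12\min\rho$. Put $E_k=1+\|(\rho',u')\|_{H^k}^2$. Differentiate $k$ times the equations for $\p_t\rho'$ and $\p_tu'$. On $[0,T_h)$, the $C^2$ bound and the Moser inequalities give
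\[
\frac d{dt}E_k+c\|\nabla u'\|_{H^k}^2\le C_kE_k^{1/2}\|\nabla u'\|_{H^k}+C_k(1+\|R'\|_{C^{k+1}_x})E_k .
\]
Hence every $E_k$ is bounded on $[0,T_h)$, uniformly in $h$.

Now let $\sigma=\rho'-\rho$ and $v=u'-u-Y/\rho'$. Subtracting the equations, and using $-\dv R'=-\dv R+\p_tY$, we get the pointwise bounds
\begin{align*}
\big|\rho'(\p_t+u'\cdot\nabla)v-\cL v+\nabla(P(\rho')-P(\rho))\big|&\le C(|\sigma|+|v|+h),\\
\big|(\p_t+u'\cdot\nabla)\sigma\big|&\le C(|\sigma|+|v|+|\nabla v|+h).
\end{align*}
Testing with $v$ and $\sigma$ yields $\|(\sigma,v)\|_{L^2_x}\le Ch$ on $[0,T_h)$. By interpolation, $\|(\rho'-\rho,u'-u)\|_{C^k_x}\le C_kh^{1/2}$ for every $k$. For small $h$ the solution therefore extends to $[0,T]$ and has the stated properties.
\end{proof}

\section{Constructions of momentum and density perturbations}\label{Sec-pert}

\subsection{Building blocks}

At small parabolic scales the pressure is negligible. Accordingly, our building blocks solve the two-dimensional pressureless system
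\begin{equation}\label{cell}
\left\{\begin{aligned}
&\p_\tau\varrho+\dv_z(\varrho w)=0,\\
&\p_\tau(\varrho w)+\dv_z\big(\varrho w\otimes w-\bS(\nabla_zw)+S\big)=0,
\end{aligned}\right.
\qquad S=S^{\mathsf T}\ge0,
\end{equation}
on the long torus $\T_\ell=\T\times(\R/2\pi\ell\Z)$. They depend on an ambient density $r$ and an amplitude $a$.

\begin{proposition}[Building blocks]\label{Prop-cell}
For every $\delta\in(0,\frac12)$ there is $\theta=\theta(\delta,\mu,\nu)\in(0,1)$ with the following property. Let $\delta'\in(0,\delta)$, $M>0$, $q\in[1,2)$ and $\ve>0$. Then there are $\ell\in\N$, $\tau_*>0$ and a smooth solution $(\varrho,w,S)$ to \eqref{cell} on $\R\times\T_\ell$, depending smoothly on $(r,a)\in[1-\delta',1+\delta']\times[-M,M]$, such that
\begin{align}
&|\varrho-1|<\delta,\qquad(\varrho,w,S)=(r,0,0)\ \text{ for }\tau\notin[0,\tau_*],\label{c1}\\
&\Big|\int\av{\varrho w\otimes w+S}\,d\tau-a^2e_1\otimes e_1\Big|\le\ve,\label{c2}\\
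&\int\av{\tr S}\,d\tau\le(1-\theta)a^2+\ve,\label{c3}\\
&|\nabla_zw|\le\omega(z_2),\qquad\tau_*\av{\omega^q}^{1/q}\le\ve .\label{c4}
\end{align}
Here $\omega$ is a bounded function independent of $\tau,r,a$.
\end{proposition}

We first work on $\T\times\R$. A \emph{strip flow} is a smooth solution to \eqref{cell} on a compact time interval with two properties:
\begin{itemize}
\item $w$ and $S$ vanish near the ends of the time interval;
\item for large $|z_2|$ we have $\varrho=r$, $w=0$ and $S=c(\tau)e_2\otimes e_2$, where $c\ge0$.
\end{itemize}
We call $\int c\,d\tau$ its \emph{background impulse}. The stress inside the strip may be very large, since averaging over $\T_\ell$ will divide it by $\ell$. The background impulse is not reduced by this averaging, so it has to be small.

Fix a smooth nondecreasing function $g$ with $g=0$ on $(-\infty,1]$, $g=1$ on $[2,\infty)$ and $g'\ge1$ on $[\frac43,\frac53]$.

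\subsection{Pumping flows}

A bar denotes the average in $z_1$. For $\bar f=0$, let $\p_1^{-1}f$ be the primitive in $z_1$ with zero average. Let $\p_2^{-1}f=\int_{-\infty}^{z_2}f$.

\begin{lemma}\label{Lem-pump}
Let $\varrho^0(z_2)$ and $\varrho^1(z_2)$ be smooth even functions with values in $(1-\delta,1+\delta)$. Assume that they equal $r$ for large $|z_2|$ and that $\int(\varrho^1-\varrho^0)\,dz_2=0$. For every $\ve>0$ there is a strip flow that takes $\varrho^0$ to $\varrho^1$, satisfies $|\varrho-1|<\delta$, and has background impulse at most $\ve$.

Suppose that the profiles depend smoothly on $r$ in a compact interval, and that $\varrho^0-r$ and $\varrho^1-r$ are supported in a fixed compact set. Then the flow depends smoothly on $r$, and its duration, its width and $c$ do not depend on $r$.
\end{lemma}

\begin{proof}
Put
\[
\bar\varrho=\varrho^0+g(\tau)(\varrho^1-\varrho^0),\qquad\bar m=-g'(\tau)\,\p_2^{-1}(\varrho^1-\varrho^0).
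\]
Then $\p_\tau\bar\varrho+\p_2\bar m=0$, and $\bar m$ is odd in $z_2$ and compactly supported. Choose a cutoff $0\le\chi(\tau,z_2)\le1$ that equals $1$ on $\supp\bar m$ and is supported in a box $[\frac12,\frac52]\times[-L,L]$. For $\gamma>0$ define
\begin{equation}\label{pump}
\varrho=\bar\varrho\,(1+\gamma\chi\cos z_1),\qquad w_2=\frac{2\bar m\cos z_1}{\gamma\bar\varrho},\qquad\varrho w_1=-\p_1^{-1}\big(\p_\tau\varrho+\p_2(\varrho w_2)\big).
\end{equation}
We fix $\gamma$ so small that $|\varrho-1|<\delta$. The point of \eqref{pump} is that
\[
\overline{\varrho w_2}=\bar m,\qquad\overline{w_2}=0 .
\]
By the first identity, $w_1$ is well defined, and the continuity equation holds. The total momentum vanishes, because $\overline{\varrho w_1}=0$ and $\bar m$ is odd.

Next slow the flow down: replace $(\varrho,w)$ by $(\varrho(\tau/\Lambda,z),\Lambda^{-1}w(\tau/\Lambda,z))$ for $0\le\tau\le3\Lambda$. The force
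\[
f=\p_\tau(\varrho w)+\dv(\varrho w\otimes w-\bS(\nabla w))
\]
is supported where $(\tau,z_2)\in Q:=[\frac\Lambda2,\frac{5\Lambda}2]\times[-L,L]$, and $\int\bar f\,dz_2=0$. So $\p_2^{-1}\bar f$ is also supported in $Q$. Since $\overline{\bS_{22}}=\kappa\,\p_2\overline{w_2}=0$, we have
\[
\Pi:=-\p_2^{-1}\bar f_2=-\p_2^{-1}\p_\tau\overline{\varrho w_2}-\overline{\varrho w_2^2},\qquad|\Pi|\le C\Lambda^{-2},
\]
with $C$ independent of $\Lambda$. Choose $c\in C_c^\infty((0,3\Lambda))$ with $0\le c\le(C+1)\Lambda^{-2}$, the upper bound being attained on $[\frac\Lambda2,\frac{5\Lambda}2]$. Fix $\Lambda$ so large that $\int c\,d\tau\le\ve$. Define
\begin{align*}
S_{22}&=c+\Pi,\\
S_{12}=S_{21}&=-\p_1^{-1}(f_2-\bar f_2)-\p_2^{-1}\bar f_1,\\
S_{11}&=-\p_1^{-1}(f_1+\p_2S_{12})+H\chi_1(\tau,z_2),
\end{align*}
where $0\le\chi_1\in C_c^\infty((0,3\Lambda)\times\R)$ equals $1$ on $Q$. Then $\dv S=-f$ for every constant $H$. On $Q$ we have $S_{22}\ge\Lambda^{-2}$, so $S\ge0$ there once $H$ is large. Outside $Q$ the matrix $S$ is diagonal with nonnegative entries. All choices can be made uniformly in $r$.
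\end{proof}

\subsection{Shear in an expanding layer}

The essential point in the next lemma is that $K_0$ does not depend on $\ve$.

\begin{lemma}\label{Lem-core}
There is $K_0=K_0(\delta,\mu,\nu)$ with the following property. For every $\ve>0$ there are $W\ge2$, $K\in[0,K_0]$ and a family of strip flows with $r=1$, indexed by $A\in\R$ and independent of $z_1$, such that:
\begin{enumerate}[(i)]
\item initially $\varrho=1$, and at all times $\varrho$ is even in $z_2$ and $|\varrho-1|\le\delta/2$;
\item $\varrho-1$, $w$ and $S-c\,e_2\otimes e_2$ are supported in $\{|z_2|\le2W\}$, and $\int c\,d\tau\le\ve$;
\item $\varrho,w_2,S_{22},c$ do not depend on $A$, while $w_1,S_{12}$ are linear in $A$ and $S_{11}$ is quadratic in $A$;
\item $\iint\varrho w_1^2\,dz_2\,d\tau=A^2$ and $\iint S_{11}\,dz_2\,d\tau=KA^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a mass coordinate $\zeta$. That is, we prescribe a map $z_2=X(\tau,\zeta)$ and set $v=\p_\zeta X$, $\varrho=1/v$ and $w_2=\p_\tau X$. The continuity equation then holds, and the momentum equations become
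\begin{equation}\label{lag}
\p_\tau w_1+\p_\zeta\Big(S_{12}-\frac\mu v\p_\zeta w_1\Big)=0,\qquad\p_\tau w_2+\p_\zeta\Big(S_{22}-\frac\kappa v\p_\zeta w_2\Big)=0 .
\end{equation}
The entry $S_{11}$ does not appear in them. Constants in this proof depend only on $\mu,\nu$ and the fixed cutoffs.

\smallskip
\noindent\emph{The expansion.} Let $\Gamma(\tau,\zeta)=\tau^{-1/4}\exp(-\zeta^2/(6\kappa\tau))$. For every $\kappa'\in[\frac34\kappa,\frac32\kappa]$,
\begin{equation}\label{barrier}
\Gamma_\tau-\kappa'\Gamma_{\zeta\zeta}=\Gamma\Big[\Big(\frac{\kappa'}{3\kappa}-\frac14\Big)\frac1\tau+\Big(1-\frac{2\kappa'}{3\kappa}\Big)\frac{\zeta^2}{6\kappa\tau^2}\Big]\ge0 .
\end{equation}
Fix $0\le\chi\in C_c^\infty((-2,2)^2)$, even in its second variable and equal to $1$ on $[-1,1]^2$. For $0\le\tau\le3W^2$ put
\[
\chi_W=\chi(\tau/W^2,\zeta/W),\qquad\Psi=g(\tau)\,\Gamma\chi_W .
\]
We have $\Gamma(\tau,\zeta)=W^{-1/2}\Gamma(\tau/W^2,\zeta/W)$. Also, $\Gamma$ and $\Gamma_\zeta$ are bounded on $(0,2]\times[-2,2]$ away from the origin. Therefore
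\begin{equation}\label{cut}
|\Gamma\,\p_\tau\chi_W|+|\Gamma_\zeta\,\p_\zeta\chi_W|+|\Gamma\,\p^2_\zeta\chi_W|\le CW^{-5/2}.
\end{equation}
Together with $|\Gamma_{\zeta\zeta}|\le C\tau^{-5/4}$, this gives $\int|\Psi_{\zeta\zeta}|\,d\tau\le C_0$, uniformly in $\zeta$ and $W$. Set
\[
\beta=\frac\delta{4C_0},\qquad X(\tau,\zeta)=\zeta-\beta\int_0^\tau\Psi_\zeta\,d\tau' .
\]
Then $|v-1|\le\delta/4$. So $X(\tau,\cdot)$ is an odd diffeomorphism of $\R$, equal to the identity for $|\zeta|\ge2W$, and (i) holds.

Since $w_2=-\beta\Psi_\zeta$, the second equation in \eqref{lag} is solved by
\[
S_{22}=\beta\Big(\Psi_\tau-\frac\kappa v\Psi_{\zeta\zeta}\Big)+c(\tau).
\]
We have $\kappa/v\in[\frac34\kappa,\frac32\kappa]$, so \eqref{barrier} and \eqref{cut} give
\[
\Psi_\tau-\frac\kappa v\Psi_{\zeta\zeta}\ge g'\,\Gamma\chi_W-C_1W^{-5/2}\mathbf 1_{[1,2W^2]}(\tau).
\]
Choose $c\in C_c^\infty((0,3W^2))$ with $0\le c\le\beta C_1W^{-5/2}$, the upper bound being attained on $[1,2W^2]$. Then $\int c\,d\tau\le3\beta C_1W^{-1/2}\le\ve$ for large $W$. Moreover,
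\begin{equation}\label{S22}
S_{22}\ge0\ \text{ everywhere},\qquad S_{22}\ge c_0\beta\ \text{ on }\ Q_0=[\tfrac43,\tfrac53]\times[-1,1],
\end{equation}
where $c_0=\min_{Q_0}\Gamma>0$.

\smallskip
\noindent\emph{The shear.} Fix a smooth $\psi(\tau,\zeta)$, supported in the interior of $Q_0$, with $\iint\psi_\zeta^2\,d\zeta\,d\tau=1$. Put
\[
w_1=A\psi_\zeta,\qquad S_{12}=A\Big(\frac\mu v\psi_{\zeta\zeta}-\psi_\tau\Big),\qquad S_{11}=\frac{S_{12}^2}{S_{22}}\,\mathbf 1_{Q_0}.
\]
The first equation in \eqref{lag} holds, and $S$ is smooth and positive semidefinite. Since $dz_2=v\,d\zeta$, we obtain (iv) with
\[
K=\iint_{Q_0}\frac v{S_{22}}\Big(\frac\mu v\psi_{\zeta\zeta}-\psi_\tau\Big)^2d\zeta\,d\tau\le\frac C\beta=:K_0,
\]
by \eqref{S22}. Properties (ii) and (iii) hold by construction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop-cell}]
Let $\theta=1/(1+K_0)$, and apply Lemma \ref{Lem-core} with $\ve/4$ in place of $\ve$. Take $\gamma>0$ with $\delta'(1+\gamma)<\delta$. Take an even function $\chi_2\in C_c^\infty(\R)$ with
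\[
\chi_2=1\ \text{ on }[-2W,2W],\qquad-\gamma\le\chi_2\le1,\qquad\int\chi_2\,dz_2=0 .
\]
The profile $\varrho^1=r+(1-r)\chi_2$ equals $1$ on $[-2W,2W]$, and $|\varrho^1-1|\le\delta'(1+\gamma)<\delta$. We run three strip flows in succession, each with background impulse at most $\ve/4$.
\begin{enumerate}[(1)]
\item A pumping flow takes the constant density $r$ to $\varrho^1$.
\item The flow of Lemma \ref{Lem-core} acts on $\{|z_2|\le2W\}$. Elsewhere the fluid stays at rest, with density $\varrho^1$ and stress $c\,e_2\otimes e_2$. The final density $\varrho^2$ is even and satisfies $|\varrho^2-1|<\delta$ and $\int(\varrho^2-r)\,dz_2=0$.
\item A pumping flow takes $\varrho^2$ back to $r$.
\end{enumerate}
The result is a strip flow on an interval $[0,\tau_*]$. For $|z_2|\ge L$ it reduces to $(r,0,c(\tau)e_2\otimes e_2)$, and $\tau_*,L,c$ do not depend on $r$ or $A$. For $\pi\ell>L$ we regard it as a flow on $\T_\ell$, extend it by $(r,0,0)$ in time, and choose
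\[
A=a\Big(\frac{2\pi\ell}{1+K}\Big)^{1/2}.
\]
Then \eqref{c1} holds.

In $\int\av{\varrho w\otimes w+S}\,d\tau$, the terms quadratic in $A$ contribute exactly $a^2e_1\otimes e_1$. Of this, $S_{11}$ accounts for $a^2K/(1+K)\le(1-\theta)a^2$. The background stress contributes at most $3\ve/4$. All other terms are supported in $\{|z_2|\le L\}$ and bounded by $C(1+|A|)$, with $C$ independent of $\ell$. They contribute $O(\ell^{-1/2})$. Thus \eqref{c2} and \eqref{c3} hold for large $\ell$.

Finally we may take $\omega=C\ell^{1/2}\mathbf 1_{\{|z_2|\le L\}}$. Then $\av{\omega^q}^{1/q}=O(\ell^{1/2-1/q})\to0$, which gives \eqref{c4}.
\end{proof}

\subsection{Momentum and density perturbations}

We now begin the proof of Theorem \ref{Thm-iter}, with $\theta$ from Proposition \ref{Prop-cell}. The parameters are chosen in the order $\eta,h,\ve,\lambda$. Constants $C$ are independent of all four. Constants $C_\eta$ are independent of $h,\ve,\lambda$. Constants in $O(\cdot)$ are independent of $\lambda$ only. It suffices to prove the theorem with $C\eta$ in place of $\eta$, for $\eta\le1$.

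\medskip
\noindent\textbf{Amplitudes.} There are rational unit vectors $k^{(i)}$ and smooth functions $b_i$, with $\supp_tb_i\subset I\cap(0,T)$, such that
\begin{equation}\label{Rt}
\wt R=\sum_{i=1}^{i_0}b_i^2\,k^{(i)}\otimes k^{(i)}\quad\text{satisfies}\quad\|R-\wt R\|_{L^1_tC_x}\le\eta .
\end{equation}
To see this, take a fine partition of unity consisting of squares of smooth functions. Freeze and diagonalize $R$ on each patch, and approximate the eigenvectors by rational unit vectors. Then multiply by the square of a temporal cutoff. Fix also $\chi\in C_c^\infty(I\cap(0,T))$ equal to $1$ near $\bigcup_i\supp_tb_i$.

To each time $(l+i/i_0)h$, with $l\in\Z$ and $1\le i\le i_0$, attach the direction $k^{(i)}$ and the value of $h^{1/2}b_i$ at that time. Discard the amplitudes that vanish identically. This gives distinct times $t_j$, directions $k_j$ and smooth amplitudes $a_j(x)$, for $1\le j\le J$. Put
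\[
D_j=a_j^2\,k_j\otimes k_j,\qquad Z_0(t)=\int_0^t\wt R\,dt'-\sum_{t_j\le t}D_j,\qquad\hat\rho=\rho-\dv\dv\Big(\chi\int_0^tZ_0\,dt'\Big).
\]
Comparing integrals with Riemann sums gives
\begin{equation}\label{Z0}
\|Z_0\|_{L^\infty_tC^3_x}\le C_\eta h,\qquad\Big|\sum_j\int a_j^2\,dx-\cT(\wt R)\Big|\le C_\eta h .
\end{equation}
Below, $h$ is fixed sufficiently small in terms of $\eta$. In particular $C_\eta h\le\eta$, and $|\hat\rho/\rho_*-1|\le\delta'$ for some $\delta'<\delta$. We then apply Proposition \ref{Prop-cell} with this $\delta'$, with $M>\max_j\|a_j\|_{C_x}$, with $q=2-1/n$, and with $J\ve\le\eta$.

\medskip
\noindent\textbf{Principal perturbation.} Each $k_j$ has an orthogonal rational unit vector $k_j^\perp$: take the image of $e_2$ under a rational reflection sending $e_1$ to $k_j$. Let $N_0$ be a common denominator of all these vectors. The fast variable $y$ ranges over $(\R/2\pi N_0\ell\Z)^d$. The map $y\mapsto(k_j\cdot y,k_j^\perp\cdot y)$ is a surjective homomorphism onto $\T_\ell$, so it preserves averages.

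Let $r_j(x)=\hat\rho(t_j,x)$ and $\rho_j^*(x)=\rho_*(t_j,x)$. Evaluate the building block with parameters $r=r_j/\rho_j^*$ and $a=a_j$ at the point $(\tau/\rho_j^*,\,k_j\cdot y,\,k_j^\perp\cdot y)$. With $O_j$ the $d\times2$ matrix whose columns are $k_j$ and $k_j^\perp$, define
\[
\varrho_j=\rho_j^*\,\varrho,\qquad w_j=\frac{O_jw}{\rho_j^*},\qquad S_j=\frac{O_jS\,O_j^{\mathsf T}}{\rho_j^*}.
\]
These are smooth functions of $(\tau,x,y)$. They equal $(r_j,0,0)$ for $\tau\notin[0,\tau^*]$, where $\tau^*=\tau_*\max\rho_*$. Put
\[
V_j=\varrho_jw_j,\qquad F_j=\varrho_jw_j\otimes w_j-\bS(\nabla_yw_j)+S_j .
\]
The rescaling preserves \eqref{cell} and the time integrals in \eqref{c2} and \eqref{c3}. For $d\ge3$, the components of $\bS$ orthogonal to $k_j$ and $k_j^\perp$ have zero $y$-divergence. Hence
\begin{equation}\label{cellj}
\p_\tau\varrho_j+\dv_yV_j=0,\qquad\p_\tau V_j+\dv_yF_j=0,\qquad\av{\varrho_j}=r_j,\qquad\av{V_j}=0 .
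\end{equation}
Since $\av{\bS(\nabla_yw_j)}=0$, the mismatch $E_j(x)=\int\av{F_j}\,d\tau-D_j$ satisfies $|E_j|\le\ve$.

Introduce the potentials
\[
\vartheta_j=\Delta_y^{-1}(\varrho_j-r_j),\qquad\Omega_j=\Delta_y^{-1}(\nabla_yV_j-\nabla_yV_j^{\mathsf T})-\p_\tau\vartheta_j\,\Id .
\]
By \eqref{cellj}, $\dv_y\Omega_j=V_j$ and $\av{\Omega_j}=0$. For $\lambda\in N_0\ell\,\N$ and a function $f(\tau,x,y)$, write
\[
[f]_j(t,x)=f(\lambda^2(t-t_j),x,\lambda x).
\]
The principal perturbations are
\begin{equation}\label{principal}
\rho_j^{(p)}=\lambda^{-2}\Delta[\vartheta_j]_j,\qquad m_j^{(p)}=\dv[\Omega_j]_j=\lambda[V_j]_j+[\dv_x\Omega_j]_j .
\end{equation}
The first part of $\Omega_j$ is skew-symmetric, so $\p_t\rho_j^{(p)}+\dv m_j^{(p)}=0$. Both perturbations are supported in the \emph{window} $[t_j,t_j+\tau^*\lambda^{-2}]$. For large $\lambda$ the windows are disjoint and lie in the interior of $\{\chi=1\}$.

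\medskip
\noindent\textbf{Temporal corrector.} Take $0\le\phi\in C_c^\infty((0,\tau^*))$ with integral one, and define
\[
Z(t)=\int_0^t\Big(\wt R-\lambda^2\sum_j\big[\av{F_j}-\phi E_j\big]_j\Big)dt',\qquad Y=\chi\int_0^tZ\,dt' .
\]
We have $\int(\av{F_j}-\phi E_j)\,d\tau=D_j$. So $Z=Z_0$ outside the windows, and $\|Z\|_{C^3_x}=O(1)$ inside them. In particular,
\begin{equation}\label{ZZ}
\|Z-Z_0\|_{L^1_tC^3_x}=O(\lambda^{-2}).
\end{equation}

The new density and momentum are
\begin{equation}\label{new}
\rho'=\rho-\dv\dv Y+\sum_j\rho_j^{(p)},\qquad m'=m+\dv\p_tY+\sum_jm_j^{(p)} .
\end{equation}
They are smooth and solve the continuity equation. They satisfy the first inclusion in \eqref{it-supp}.

\subsection{Verification of inductive estimates for density and velocity}

Outside the windows, \eqref{Z0} and \eqref{ZZ} give
\[
\|\rho'-\hat\rho\|_{C^1_x}=O(\lambda^{-2}),\qquad\|(\rho'-\rho,m'-m)\|_{C^1_x}\le C_\eta h+O(\lambda^{-2}).
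\]
The flux $\cF$ is a continuous function of $(\rho,m,\nabla\rho,\nabla m)$, and $\Phi$ is continuous. So we can fix $h$, before the building block is chosen, such that for all large $\lambda$ and all $t$ outside the windows
\begin{equation}\label{outside}
\|u'-u\|_{C^1_x}+\|\cF(\rho',m')-\cF(\rho,m)\|_{C_x}+\big|\Phi(\|u'\|_{C_x})-\Phi(\|u\|_{C_x})\big|\le\eta .
\end{equation}

Consider the $j$-th window. The function $\hat\rho$ is Lipschitz in time with values in $C^1_x$. Hence, by \eqref{ZZ}, $\rho-\dv\dv Y=r_j+O(\lambda^{-2})$ in $C^1_x$. Also $m+\dv\p_tY=O(1)$ in $C^1_x$. By \eqref{principal},
\begin{equation}\label{inside0}
\begin{aligned}
\rho'&=[\varrho_j]_j+O(\lambda^{-1}),&\qquad\nabla\rho'&=\lambda[\nabla_y\varrho_j]_j+O(1),\\
m'&=\lambda[V_j]_j+O(1),&\nabla m'&=\lambda^2[\nabla_yV_j]_j+O(\lambda).
\end{aligned}
\end{equation}
By \eqref{c1} and compactness, $\sup|\varrho_j/\rho_j^*-1|<\delta$. Together with $|\hat\rho/\rho_*-1|\le\delta'$, this proves \eqref{it-rho} for large $\lambda$. Dividing in \eqref{inside0}, we get
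\begin{equation}\label{inside}
u'=\lambda[w_j]_j+O(1),\qquad\nabla u'=\lambda^2[\nabla_yw_j]_j+O(\lambda).
\end{equation}

The windows have total length $O(\lambda^{-2})$. By \eqref{inside} and interpolation, their contribution to $\|u'-u\|_{L^p_tC^s_x}$ is $O(\lambda^{1+s-2/p})$. This tends to zero in the range \eqref{spaces}. By \eqref{c4}, their contribution to $\|u'-u\|_{L^1_tW^{1,q}_x}$ is at most
\[
CJ\tau_*\av{\omega^q}^{1/q}+O(\lambda^{-1})\le C\eta+O(\lambda^{-1}).
\]
Their contribution to $\cN(u')$ is at most $J\tau^*\lambda^{-2}\Phi(C_*\lambda)$, with $C_*$ independent of $\lambda$. Take $y_i\to\infty$ with $\Phi(y_i)/y_i^2\to0$, and let $\lambda$ be the largest multiple of $N_0\ell$ with $C_*\lambda\le y_i$. Along this sequence the last contribution tends to zero. Combined with \eqref{outside}, these bounds prove \eqref{it-u}.

\section{Reynolds stress}\label{Sec-stress}

\subsection{Decomposition of Reynolds stress}

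Put $G_j=\p_\tau\Omega_j+F_j-\av{F_j}$. By \eqref{cellj},
\[
\dv_yG_j=0,\qquad\av{G_j}=0 .
\]
The matrix $G_j$ need not be symmetric. Let $\cR_y$ be the operator $\cR$ in the variable $y$, and define the symmetric matrices
\[
Q_j=\cR_y\dv_xG_j,\qquad B_j=\lambda^{-1}\big([Q_j]_j-\cR[\dv_xQ_j]_j\big).
\]
We have
\[
\dv[G_j]_j=[\dv_xG_j]_j=\lambda^{-1}\big(\dv[Q_j]_j-[\dv_xQ_j]_j\big).
\]
This identity shows that $[\dv_xQ_j]_j$ has mean zero on $\T^d$. Hence
\begin{equation}\label{Bj}
\dv B_j=\dv[G_j]_j,\qquad\|B_j\|_{C_x}=O(\lambda^{-1}),
\end{equation}
and $B_j$ is supported in the $j$-th window.

We now differentiate \eqref{new} in time. By \eqref{principal} and \eqref{Bj},
\[
\p_tm_j^{(p)}=\lambda^2\dv[\p_\tau\Omega_j]_j=\lambda^2\dv\big(B_j-[F_j-\av{F_j}]_j\big).
\]
Since $\chi=1$ on the support of $\p_tZ$,
\[
\p_t^2Y=\wt R-\lambda^2\sum_j\big[\av{F_j}-\phi E_j\big]_j+2\chi'Z+\chi''\int_0^tZ\,dt' .
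\]
The terms containing $\av{F_j}$ cancel. Using $\p_tm=-\dv(\cF(\rho,m)+R)$, we arrive at
\begin{equation}\label{decomp}
\p_tm'+\dv\Big(\cF(\rho',m')+\lambda^2\sum_j[S_j]_j\Big)=\dv\cE .
\end{equation}
Here $\cE=\cE_{flux}+\cE_{osc}+\cE_{tem}+\cE_{app}$ is the sum of the symmetric matrices
\begin{align*}
\cE_{flux}&=\cF(\rho',m')-\cF(\rho,m)-\lambda^2\sum_j[F_j-S_j]_j,&\cE_{osc}&=\lambda^2\sum_jB_j,\\
\cE_{tem}&=2\chi'Z+\chi''\int_0^tZ\,dt',&\cE_{app}&=\wt R-R+\lambda^2\sum_j[\phi E_j]_j .
\end{align*}

\subsection{Verification of the decay of Reynolds stress}

We estimate the four errors in $L^1_tC_x$.

\smallskip
\noindent\textbf{(i) Flux error.} Outside the windows, $|\cE_{flux}|\le\eta$ by \eqref{outside}. In the $j$-th window the pressure is bounded, and \eqref{inside0} and \eqref{inside} give
\[
\cF(\rho',m')=\lambda^2\big[\varrho_jw_j\otimes w_j-\bS(\nabla_yw_j)\big]_j+O(\lambda).
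\]
So $\cE_{flux}=O(\lambda)$ there, and $\|\cE_{flux}\|_{L^1_tC_x}\le T\eta+O(\lambda^{-1})$.

\smallskip
\noindent\textbf{(ii) Oscillation error.} By \eqref{Bj}, $\|\cE_{osc}\|_{L^1_tC_x}=O(\lambda^{-1})$.

\smallskip
\noindent\textbf{(iii) Temporal error.} By \eqref{Z0} and \eqref{ZZ}, $\|\cE_{tem}\|_{L^1_tC_x}\le C_\eta h+O(\lambda^{-2})\le\eta+O(\lambda^{-2})$.

\smallskip
\noindent\textbf{(iv) Approximation error.} By \eqref{Rt} and $|E_j|\le\ve$, $\|\cE_{app}\|_{L^1_tC_x}\le\eta+J\ve\le2\eta$.

\smallskip
Thus $\|\cE\|_{L^1_tC_x}\le C\eta$ for large $\lambda$. The field $\cE$ is continuous, and its temporal support is a compact subset of $I$. Choose a smooth function $e(t)\ge\|\cE(t)\|_{C_x}$, supported in $I$, with $\int e\,dt\le C\eta$. The new Reynolds stress is
\[
R'=\lambda^2\sum_j[S_j]_j+e(t)\Id-\cE .
\]
It is positive semidefinite, and by \eqref{decomp} the triple $(\rho',m',R')$ is a relaxed solution. We have $\supp_tR'\subset I$, and $R'$ is smooth if $P$ and $R$ are.

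For smooth $f(\tau,x,y)$ with compact support in $\tau$, periodic averaging gives
\[
\lambda^2\iint[f]_j\,dx\,dt\longrightarrow\iint\av f\,dx\,d\tau\qquad(\lambda\to\infty).
\]
By \eqref{Rt} and \eqref{Z0}, $\sum_j\int a_j^2\,dx\le\cT(R)+C\eta$. Hence, for large $\lambda$, \eqref{c3} yields
\[
\cT(R')\le\sum_j\iint\av{\tr S_j}\,dx\,d\tau+C\eta\le(1-\theta)\cT(R)+C\eta .
\]
In the same way, \eqref{outside}, \eqref{inside0}, \eqref{inside} and \eqref{c2} yield
\[
\int_0^T\!\!\int\rho'|u'-u|^2\,dx\,dt+\cT(R')\le\sum_j\iint\av{\varrho_j|w_j|^2+\tr S_j}\,dx\,d\tau+C\eta\le\cT(R)+C\eta .
\]
These are \eqref{it-R} and \eqref{it-L2}. This finishes the proof of Theorem \ref{Thm-iter}.\qed

\section{Proof of main results}\label{Sec-proofs}

\begin{proof}[Proof of Theorem \ref{Thm-h}]
Let $\wt m=\wt\rho\wt u$. By \eqref{admissible}, $\p_t\wt m$ has mean zero. So $(\wt\rho,\wt m,R_0)$ is a relaxed solution if
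\[
R_0=C\,\Id-\cR\p_t\wt m-\cF(\wt\rho,\wt m)
\]
with $C$ large. What follows applies to any $R_0$ that makes the triple a relaxed solution, provided that $R_0$ is smooth when $P$ is.

Fix $n\in\N$ and a small $\epsilon>0$. Starting from this triple, we construct relaxed solutions $(\rho_l,m_l,R_l)$, $l\ge0$, with the same initial data. The steps are grouped in stages $i=1,2,\dots$. Let $\delta_i=2^{-i}\epsilon$ and $I^{(0)}=[0,T]$. Stage $i$ has two parts.
\begin{enumerate}[(a)]
\item If $P$ is smooth, apply Lemma \ref{Lem-conc} once, with $I=I^{(i-1)}$ and $N=i$, and let $I^{(i)}=I'$. Take the tolerance so small that the density changes by a relative amount less than $\delta_i$. If $P$ is not smooth, skip this step and let $I^{(i)}=[0,T]$.
\item Let $\rho_*$ be the current density. Apply Theorem \ref{Thm-iter} with this $\rho_*$, with $\delta=\delta_i$ and with $I=I^{(i)}$. Repeat with the same $\rho_*$ until $\cT(R_l)\le2^{-i}$.
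\end{enumerate}
At the $l$-th step we take the tolerance to be at most $\eta_l$, where
\begin{equation}\label{etal}
\eta_l\Big(1+2\max_{l'\le l}\|u_l-u_{l'}\|_{C_{t,x}}\Big)\le2^{-l-1}\epsilon .
\end{equation}
Since $\eta_l\to0$ and $\theta$ is fixed within a stage, \eqref{it-R} shows that each stage ends after finitely many steps.

By \eqref{it-rho}, during stage $i$ the function $\log\rho_l$ stays within $C\delta_i$ of its value at the start of the stage. Thus $\rho_l$ converges uniformly to a continuous $\rho$, and $|\log(\rho_l/\wt\rho)|\le C\epsilon$. In particular $\rho_l\ge c_*:=\frac12\min\wt\rho$. In both kinds of step we can arrange that
\begin{gather}
\|u_{l+1}-u_l\|_{(n+l)}\le\eta_l,\qquad\cN(u_{l+1})\le\cN(u_l)+\eta_l,\label{step1}\\
c_*\|u_{l+1}-u_l\|^2_{L^2_{t,x}}+\cT(R_{l+1})\le\cT(R_l)+\eta_l .\label{step2}
\end{gather}
By \eqref{step2} and the stopping rule, $\cT(R_l)\to0$. As $R_l\ge0$, this means that $R_l\to0$ in $L^1_{t,x}$. By \eqref{step1}, $u_l$ converges in all the spaces \eqref{spaces} to some $u$, and $\|u-\wt u\|_{(n)}\le\epsilon$. Fatou's lemma gives $\cN(u)\le\cN(\wt u)+\epsilon$.

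To obtain convergence in $L^2_{t,x}$, write for $l'<l''$
\[
\|u_{l''}-u_{l'}\|_{L^2_{t,x}}^2=\sum_{l=l'}^{l''-1}\Big(\|u_{l+1}-u_l\|_{L^2_{t,x}}^2+2\iint(u_{l+1}-u_l)\cdot(u_l-u_{l'})\,dx\,dt\Big).
\]
The first terms telescope by \eqref{step2}. The cross terms are controlled by \eqref{etal}, because $\|u_{l+1}-u_l\|_{L^1_{t,x}}\le\eta_l$. We obtain
\begin{equation}\label{L2}
\|u_{l''}-u_{l'}\|_{L^2_{t,x}}^2\le c_*^{-1}\cT(R_{l'})+(1+c_*^{-1})2^{-l'}\epsilon .
\end{equation}
So $u_l\to u$ in $L^2_{t,x}$. Every term in the weak form of \eqref{NSR} now passes to the limit, and $(\rho,u)$ is a weak solution with the required data. This proves (i). It also proves (iii), if $n$ is large and $\epsilon$ is small. The identity in (ii) holds for each $(\rho_l,u_l)$, and it passes to the limit since $\dv u_l\to\dv u$ in $L^1_{t,x}$.

For (iv), let $\Sigma=\bigcap_{i\ge1}\overline{I^{(i)}}$. For each $i$, this compact subset of $(0,T)$ is covered by intervals whose lengths, raised to the power $1/i$, have sum at most $1/i$. Hence it has Hausdorff dimension zero. From stage $i$ on, the steps of type (b) do not change the density or velocity outside $I^{(i)}$. The changes made by the steps of type (a) are summable in $C_tC^N_x$ for every $N$. So all spatial derivatives of $(\rho,u)$ are continuous on $([0,T]\setminus\overline{I^{(i)}})\times\T^d$. The equations then give smoothness in time.
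\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-main}]
Let $m_0=\rho_0u_0$, and take $0\le\gamma\in C^\infty([0,T])$ with $\gamma(0)=1$. For $j\in\N$ set
\[
\wt\rho=\rho_0-\Big(\int_0^t\gamma\,dt'\Big)\dv m_0,\qquad\wt\rho\,\wt u_j=\gamma m_0+(1-\gamma)\int m_0\,dx+j\,t\sin(x_2)\,e_1 .
\]
If $\int\gamma\,dt$ is small, then $\wt\rho>0$ and $|\wt\rho-\rho_0|\le\ve_*/2$. Each pair $(\wt\rho,\wt u_j)$ satisfies \eqref{admissible} and has initial data $(\rho_0,u_0)$. Moreover, $\|\wt u_j-\wt u_{j'}\|_{L^1_tC_x}\ge c$ for all $j\ne j'$ and some $c>0$. Apply Theorem \ref{Thm-h} to each pair, with $(p,s)=(1,0)$ and tolerance $\min\{\ve_*/2,c/3\}$. The resulting weak solutions are pairwise distinct.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop-unique}]
We combine the duality method for incompressible flows (see \cite{FJR} and the appendix of \cite{CL}) with an $L^2$ estimate of the density in the spirit of \cite{Germain}. Fix $t_0\in(0,T)$. All temporal norms are taken over $(0,t_0)$, and constants are independent of $t_0$. Let
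\[
\mathcal W=\{\varphi\in H^1_tL^2_x\cap L^2_tH^2_x:\ \varphi(t_0)=0\}\subset C_tH^1_x,\qquad\mathcal A\varphi=\rho\,\p_t\varphi+\rho u\cdot\nabla\varphi+\cL\varphi .
\]
Since $u\in L^2_tL^\infty_x$, the operator $\mathcal A:\mathcal W\to L^2_{t,x}$ is bounded. Put $\mathcal B(\varphi)=-\int\cL\varphi\cdot\varphi\,dx$, which is comparable to $\|\nabla\varphi\|_{L^2_x}^2$. Multiplying $\mathcal A\varphi=f$ by $\p_t\varphi$ gives
\[
-\frac d{dt}\mathcal B(\varphi)+c\|\p_t\varphi\|_{L^2_x}^2\le C\|f\|_{L^2_x}^2+C\|u\|_{L^\infty_x}^2\mathcal B(\varphi).
\]
Gronwall's inequality, backward in time, and the ellipticity of $\cL$ yield $\|\varphi\|_{\mathcal W}\le C\|f\|_{L^2_{t,x}}$. The same bound holds along the segment joining $\mathcal A$ to $\p_t+\cL$. By the method of continuity, $\mathcal A$ is an isomorphism.

By approximation, we may test the continuity equation with $|\varphi|^2/2$. For almost every $t$ this gives
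\[
\frac12\int\rho|\varphi|^2(t)\,dx+\int_t^{t_0}\mathcal B(\varphi)\,dt'=-\int_t^{t_0}\!\!\int f\cdot\varphi\,dx\,dt' .
\]
Consequently,
\begin{equation}\label{dual}
\|\varphi\|_{L^2_tH^1_x}\le C\min\big\{\|f\|_{L^1_tL^2_x},\|f\|_{L^2_tH^{-1}_x}\big\}.
\end{equation}

Let $v=u-u_c$ and $\sigma=\rho-\rho_c$. Test the momentum equation with $\varphi$ and the continuity equation with $u_c\cdot\varphi$, which is again allowed by approximation. Subtracting, and using the equation for $u_c$, we find
\[
\iint v\cdot f=\iint\big(\sigma(\p_tu_c+u_c\cdot\nabla u_c)+\rho v\cdot\nabla u_c\big)\cdot\varphi-(P(\rho)-P(\rho_c))\dv\varphi .
\]
As $f\in L^2_{t,x}$ is arbitrary, \eqref{dual} implies
\begin{equation}\label{vest}
\|v\|_{L^\infty_tL^2_x}+\|v\|_{L^2_tH^1_x}\le C\|(\sigma,v)\|_{L^2_{t,x}} .
\end{equation}
In particular $u\in L^2_tH^1_x$. The bounded function $\sigma$ solves $\p_t\sigma+\dv(\sigma u)=-\dv(\rho_cv)$ with zero initial value. The DiPerna--Lions commutator lemma \cite{DL} therefore gives
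\[
\|\sigma(t)\|_{L^2_x}^2=-\int_0^t\!\!\int\sigma^2\dv u+2\sigma\dv(\rho_cv)\,dx\,dt'\le C\int_0^t\|\sigma\|_{L^2_x}^2+\|v\|_{H^1_x}^2\,dt' .
\]
Here we used $|\sigma^2\dv v|\le C|\sigma||\nabla v|$. With \eqref{vest}, this shows that $\|(\sigma,v)\|_{L^\infty_tL^2_x}\le C\|(\sigma,v)\|_{L^2_{t,x}}$ for every $t_0$. Gronwall's inequality gives $\sigma=0$ and $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-limit}]
For $\alpha<1$, the pair $(\rho,\alpha u)(\alpha t+(1-\alpha)T/2,x)$ is defined on a neighborhood of $[0,T]$. It solves the Euler equations with pressure $\alpha^2P$. Mollify it in space and time, and let $\alpha\to1$. This produces smooth fields $(\wt\rho_n,\wt m_n)$ and symmetric matrices $\wt F_n$ with
\[
\p_t\wt\rho_n+\dv\wt m_n=0,\qquad\p_t\wt m_n+\dv\wt F_n=0 .
\]
They converge uniformly to $(\rho,\rho u)$ and to $\rho u\otimes u+P(\rho)\Id$, respectively. Put $\wt u_n=\wt m_n/\wt\rho_n$. We let the mollification scale tend to zero so slowly that $\ve_n\|\nabla\wt u_n\|_{C_{t,x}}\to0$. Then, for suitable constants $c_n\to0$,
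\[
\wt R_n=\wt F_n-\wt\rho_n\wt u_n\otimes\wt u_n-P(\wt\rho_n)\Id+\ve_n\bS(\nabla\wt u_n)+c_n\Id
\]
is positive semidefinite and tends to zero uniformly. The triple $(\wt\rho_n,\wt m_n,\wt R_n)$ is a relaxed solution for the viscosities $(\ve_n\mu,\ve_n\nu)$.

Run the proof of Theorem \ref{Thm-h} from this triple, with the norm $\|\cdot\|_{(n)}$ and with $\epsilon\to0$ as $n\to\infty$. We obtain weak solutions $(\rho_n,u_n)$ with $\|\rho_n-\wt\rho_n\|_{C_{t,x}}+\|u_n-\wt u_n\|_{(n)}\to0$. By \eqref{L2} with $l'=0$,
\[
\|u_n-\wt u_n\|_{L^2_{t,x}}^2\le C\big(\cT(\wt R_n)+\epsilon\big)\to0,
\]
where $C$ depends only on $\min\rho$. The theorem follows.
\end{proof}

\end{document}
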